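# Smooth blow-ups of projective space with no Kähler metric of positive holomorphic sectional curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yau asked whether a projective manifold obtained by blowing up a manifold of positive holomorphic sectional curvature along a subvariety again carries such a metric. We show that the answer is no. For every $n\ge4$ there is a reduced, irreducible, singular subvariety of $\mathbb P^n$ whose blow-up is smooth and has no Kähler metric of nonnegative scalar curvature. With a non-reduced centre this already happens for $n=3$. We also show that every rationally connected manifold of dimension at least three is birational to one on which every Kähler metric has negative total scalar curvature.

## 1. Introduction

Ganchev and Mihova [GM] studied Kähler metrics whose holomorphic sectional curvature (HSC) depends only on the point and one angle. These include the $U(n)$-invariant metrics. Such metrics give $\mathrm{HSC}>0$ on the blow-up of $\mathbb P^n$ at a point [H, YZ]. In Problem 67 of [Y], Yau asked whether this is a general phenomenon:

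> If a projective manifold is obtained by blowing up a manifold with $\mathrm{HSC}>0$ along a subvariety, does it still carry a metric with $\mathrm{HSC}>0$?

All metrics here are Kähler. By Berger's averaging formula, $\mathrm{HSC}\ge0$ implies that the scalar curvature $S$ is nonnegative.

**Previous results.**

- A compact Kähler manifold with $\mathrm{HSC}>0$ is projective and rationally connected (Heier–Wong [HW], Yang [Ya]).
- Iterated point blow-ups of projective toric manifolds admit $\mathrm{HSC}>0$ (Zhang [Z]). So every rational surface does, and Yau's question has a positive answer in dimension two.
- Blowing up a smooth centre preserves the existence of a metric with $S>0$ (Hitchin [H], Brown [B], Miao–Yang [MY], Sha–Wang [SW1]).
- In each dimension $n\ge3$ there is a uniruled manifold on which every Kähler metric has negative total scalar curvature (Sha–Wang [SW2]).

The last obstruction never applies to a blow-up of $\mathbb P^n$, because Kähler classes near the hyperplane class have positive total scalar curvature.

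**Theorem A.**

1. *For every $n\ge3$ there is a projective manifold $X$ with no Kähler metric satisfying $S\ge0$, together with a birational morphism $X\to\mathbb P^n$ that is an isomorphism outside an irreducible curve in $\mathbb P^n$.*
2. *For every $n\ge4$ there is a reduced irreducible subvariety $V\subset\mathbb P^n$ of codimension two such that $\mathrm{Bl}_V\mathbb P^n$ is smooth and has no Kähler metric satisfying $S\ge0$.*

*In particular, these manifolds have no Kähler metric with $\mathrm{HSC}\ge0$.*

Part 2 answers Yau's question, as posed, in the negative. Part 1 shows that Zhang's theorem on rational surfaces fails in every higher dimension. Both show that a manifold can have Kähler metrics of positive total scalar curvature while no Kähler class contains a metric with $S>0$.

By [MY, SW1], a centre $V$ as in Theorem A must be singular. We do not settle the variant of Yau's question in which the centre is required to be smooth.

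Our second result shows that the phenomenon of [SW2] occurs in every rationally connected birational class.

**Theorem B.** *Every rationally connected projective manifold of dimension $n\ge3$ is birational to a projective manifold $X$ with $K_X\cdot L^{n-1}>0$ for all Kähler classes $L$.*

The idea behind Theorem A is as follows. The condition $S\ge0$ prevents a curve of large genus from having small area relative to its Seshadri constant (§2). On an iterated blow-up along smooth centres, one avoids this obstruction by making each exceptional divisor much smaller than the previous one. An antiflip removes that freedom (§§3–4). A determinantal construction then makes the centre reduced and irreducible (§5).

**Conventions.** Put $dd^c=\frac{i}{2\pi}\partial\bar\partial$, $\mathrm{Ric}\,\omega=-dd^c\log\omega^n$ and $S\omega^n=n\,\mathrm{Ric}\,\omega\wedge\omega^{n-1}$. We omit pull-back symbols. On a rationally connected manifold, the Kähler classes are the ample real classes.

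We use two elementary facts.

**(F1)** Let $P,Q$ be nef, with $P-Q\equiv\Delta$ effective. If $G$ is an effective divisor with no component in common with $\Delta$, then
$$G\cdot(P^{n-1}-Q^{n-1})\ge G\cdot\Delta\cdot Q^{n-2}\ge0 .$$

**(F2)** Let $R$ be a smooth, possibly disconnected curve in a projective $N$-fold, and let $A$ be a line bundle with $I_R\otimes A$ globally generated. Then $k\le N-2$ general sections of $I_R\otimes A$ cut out a smooth variety. Away from $R$ this is Bertini's theorem. Along $R$, their differentials are general sections of a generated bundle of rank $N-1$ on a curve, so they are everywhere independent.

## 2. An obstruction to nonnegative scalar curvature

The next proposition is an analogue of Ross–Thomas slope stability [RT]. Sha [S] has characterized the Kähler classes containing a metric with $S>0$ by a stability condition. We prove directly the explicit necessary condition that we need for $S\ge0$.

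Let $(X,\omega)$ be a compact Kähler $n$-fold and $L=[\omega]$. Let $\mathfrak b$ be the ideal of an effective divisor (put $k=1$) or of a submanifold of codimension $k$. On the blow-up $\hat X$ of $\mathfrak b$, write $\mathfrak b\,\mathcal O_{\hat X}=\mathcal O(-D)$ and $L_u=L-uD$.

**Proposition 2.1.** *Suppose $S(\omega)\ge0$. Let $c>0$, and let $\rho$ be a function on $X$ that is locally of the form $e^{\chi}\sum|f_i|^2$, with $\chi$ smooth and the $f_i$ generating $\mathfrak b$. If $\omega+c\,dd^c\log\rho\ge0$ on $\{\rho>0\}$, then*
$$\int_0^c\big[(K_X+kD)\cdot L_u^{n-1}-K_X\cdot L^{n-1}\big]\,du\ge0. \tag{2.1}$$

*Proof.* For a Kähler potential $\phi$, put $\mathrm{Ent}(\phi)=\int\log(\omega_\phi^n/\omega^n)\,\omega_\phi^n$. Let $\mathcal E$ and $\mathcal R$ be the functionals vanishing at $0$ with variations
$$\int\dot\phi\,\omega_\phi^n\qquad\text{and}\qquad n\int\dot\phi\;\mathrm{Ric}\,\omega\wedge\omega_\phi^{n-1}.$$
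The K-energy is $\mathcal M=\mathrm{Ent}-\mathcal R+\bar S\mathcal E$, where $\bar S$ is the average of $S$.

Let $v$ be the initial velocity of the weak geodesic from $0$ to $\phi$. The geodesic is convex in time and $\mathcal E$ is affine along it. Hence $v\le\phi$ and $\mathcal E(\phi)=\int v\,\omega^n$. The convexity theorem and slope inequality of Berman–Berndtsson [BB, Theorem 1.1 and Lemma 3.5] give
$$\mathcal M(\phi)\ge\int v(\bar S-S)\,\omega^n .$$
Since $S\ge0$, it follows that
$$\mathrm{Ent}(\phi)\ge\mathcal R(\phi)\qquad\text{whenever }\phi\le0. \tag{2.2}$$

Scale $\rho$ so that $\rho\le1/2$. For $t\ge1$ put
$$\phi_t=c\log(\rho+e^{-t})\le0,\qquad \lambda=\frac{\rho}{\rho+e^{-t}},\qquad \xi=d^c\log\rho .$$
On $\hat X\setminus D$ we have $d\xi=-\gamma$, where $\gamma$ is a smooth form on $\hat X$ representing $D$. Then $\dot\phi_t=-c(1-\lambda)$ and
$$\omega_t:=\omega+dd^c\phi_t=\omega-c\lambda\gamma+c\,d\lambda\wedge\xi\ \ge\ (1-\lambda)\omega>0 .$$

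If $P$ is a polynomial with $P(0)=0$, then $P(\lambda)\xi$ is smooth. For a closed form $\zeta$, Stokes' theorem gives
$$\int P'(\lambda)\,d\lambda\wedge\xi\wedge\zeta=\int P(\lambda)\,\gamma\wedge\zeta\ \longrightarrow\ P(1)\,D\cdot[\zeta]\qquad(t\to\infty).$$
Now expand $\dot\phi_t\,\omega_t^j$. The terms without $d\lambda$ tend to zero by dominated convergence. So for every closed $(n-j,n-j)$-form $\eta$,
$$\int\dot\phi_t\,\omega_t^j\wedge\eta\ \longrightarrow\ -j\int_0^c(c-u)\,D\cdot L_u^{j-1}\cdot[\eta]\,du=\int_0^c(L_u^j-L^j)\cdot[\eta]\,du .$$
We apply this to $\frac d{dt}\mathcal R(\phi_t)$ and to
$$\frac d{dt}\int\phi_t\,\omega_t^n=\int\dot\phi_t\big((n+1)\omega_t^n-n\,\omega\wedge\omega_t^{n-1}\big).$$
The result is
$$\frac{\mathcal R(\phi_t)}t\to-n\int_0^cK_X\cdot(L_u^{n-1}-L^{n-1})\,du,$$
$$\frac1t\int\phi_t\,\omega_t^n\to c(L_c^n-L^n)=-cn\int_0^cD\cdot L_u^{n-1}\,du .$$

Locally $\mathfrak b=(y_1,\dots,y_k)$, so $dd^c\rho\le C\big(\rho\,\omega+\sum i\,dy_j\wedge d\bar y_j\big)$. Also $dd^c\phi_t\le c\,dd^c\rho/(\rho+e^{-t})$. Hence $\omega_t^n\le C(\rho+e^{-t})^{-k}\omega^n$, and
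$$\mathrm{Ent}(\phi_t)\le C-\frac kc\int\phi_t\,\omega_t^n .$$
Insert this into (2.2), divide by $t$ and let $t\to\infty$. ∎

Let $Z\subset X$ be a smooth connected curve, and let $c>0$. Call a class $L$ **$c$-positive along $Z$** if $L\equiv cB+\sum r_iR_i$, where

- $B$ is a line bundle such that global sections generate $I_Z\otimes B$ at every point of $Z$;
- $r_i\ge0$, and the line bundles $R_i$ have no base points on $Z$.

No condition is imposed away from $Z$.

**Corollary 2.2.** *Suppose $S(\omega)\ge0$ and $L=[\omega]$ is $c$-positive along a curve $Z$ of genus $g$. Then*
$$n(n-1)\,L\cdot Z\ \ge\ c\,\big(2g-2+(n-2)\deg N_{Z/X}\big). \tag{2.3}$$

*Proof.* The sections of $I_Z\otimes B$ and of the $R_i$ define an $\omega$-plurisubharmonic function $\psi$ with analytic singularities. Near $Z$ it equals $c\log\sum|f_i|^2$ plus a smooth function, where the $f_i$ generate $I_Z$.

Choose neighbourhoods $U'\Subset U$ of $Z$ such that $\psi$ is finite on $\overline U\setminus Z$. Outside $U'$, replace $\psi$ by a regularized maximum of $\psi$ and $-C$. For large $C$ this changes nothing on $U\setminus U'$. Now $\rho=e^{\psi/c}$ satisfies the hypotheses of Proposition 2.1, with $k=n-1$. We have
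$$K_X\cdot(L_u^{n-1}-L^{n-1})=-u^{n-1}(2g-2-\deg N_{Z/X}),$$
$$D\cdot L_u^{n-1}=(n-1)u^{n-2}L\cdot Z-u^{n-1}\deg N_{Z/X}.$$
With these values, (2.1) becomes (2.3). ∎

## 3. Antiflips

This section describes a standard toric operation, generalizing the inverse of Francia's flip.

Let $Y$ be a projective manifold of dimension $n\ge3$, and let $C\subset Y$ be a smooth rational curve. Assume:

- **(H1)** In an analytic neighbourhood, $C$ is the transverse intersection of divisors $G_1,\dots,G_{n-1}$. The integers $w_j=-G_j\cdot C$ are positive and have greatest common divisor $1$.
- **(H2)** There is a nef $\mathbb Q$-divisor $N$ with $N\cdot C=0$ and $N^{\dim W}\cdot W>0$ for every irreducible subvariety $W\ne C$ of positive dimension.

By Grauert's criterion, $C$ contracts to a point of a normal space $\bar Y$. The higher cohomology of $\mathrm{Sym}^iN_{C/Y}^*\otimes\mathcal O(a)$ vanishes for $i,a\ge0$. By the theorem on formal functions and the exponential sequence, line bundles on the germ of $Y$ along $C$ are classified by their degree. The same vanishing shows that the two sections of $\mathcal O_C(1)$ extend to this germ.

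These two sections and the equations of the $G_j$ identify the germ with the germ of the zero section in
$$U=\mathrm{Tot}\Big(\bigoplus\mathcal O_{\mathbb P^1}(-w_j)\Big).$$

The variety $U$ is toric. Its lattice has basis $u_1,g_1,\dots,g_{n-1}$, and its fan has one further ray $u_2$, with
$$u_1+u_2=\sum w_jg_j .$$
The ray $g_j$ corresponds to $G_j$. The maximal cones of $U$ are obtained by omitting $u_1$ or $u_2$. Omitting one of the $g_j$ instead gives another small projective modification $U^-$ of the same affine toric variety $\bar U$.

The cone $\langle u_1,u_2\rangle$ of $U^-$ is smooth because $\gcd(w_j)=1$. Choose a projective toric resolution $\tilde U\to U^-$ that subdivides no smooth cone [CLS, Theorem 11.1.9]. Gluing it into $\bar Y$ gives a compact manifold $X\to\bar Y$. We call $X$ a **resolved antiflip** of $C$. It contains $Y\setminus C$ as an open subset.

**Lemma 3.1.** *The manifold $X$ is projective. If the $G_j$ are global effective divisors, with strict transforms $G_j'$, then every nef class $L$ on $X$ can be written as*
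$$L\equiv N'+\sum m_jG_j'+\Xi .$$
*Here $N'$ is pulled back from $\bar Y$, the $m_j$ are nonnegative, and $\Xi$ is effective and exceptional over $\bar Y$.*

*Proof.* Line bundles of degree zero on $C$ descend to $\bar Y$. So a multiple of $N$ descends, and it is ample by the Nakai–Moishezon criterion for Moishezon spaces [K1, Theorem 3.11].

The group $\mathrm{Pic}(\tilde U)_{\mathbb Q}$ is generated by the exceptional divisors and the strict transform of $\mathcal O(1)$. Near the exceptional set, the latter is proportional to the strict transform of an ample class on $Y$. Thus a relatively ample class on $\tilde U$ extends to $X$, and $X$ is projective.

Write $L\equiv N''+\Delta$, where $N''$ comes from $\bar Y$ and $\Delta$ is a real combination of $G_1'$ and exceptional divisors. Near the exceptional set, $\Delta$ is a toric divisor that is nonnegative on compact curves. Its support function is therefore convex.

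Choose a maximal cone of $\tilde U$ containing $u_1$ and $u_2$. By convexity, there is a real character $\chi$ such that $\Delta+\operatorname{div}\chi$ is effective and has coefficient zero on the rays of that cone. In particular $\chi(u_1)=\chi(u_2)=0$. So $\sum\chi(g_j)G_j$ has degree zero on $C$ and descends to $\bar Y$. Its pull-back to $X$ equals $\operatorname{div}\chi$ near the exceptional set. Add this pull-back to $\Delta$ and subtract it from $N''$. ∎

## 4. Proof of Theorem A(1)

Fix $n\ge3$ and $d=10n$. Let $p$ be the origin of $\mathbb C^n\subset\mathbb P^n$. Let $Y_0=\mathrm{Bl}_p\mathbb P^n$, with hyperplane class $H$ and exceptional divisor $E=\{e=0\}\cong\mathbb P^{n-1}$. Put
$$f_i=\prod_{a=0}^{d-1}(x_i-ax_1)\qquad(2\le i\le n).$$

The common zeros of the $f_i$ form a grid $\Sigma_0\subset E$ of $d^{n-1}$ reduced points. Let $o=[1:d:0:\dots:0]$ and $\Sigma=\Sigma_0\cup\{o\}$. Let $\Gamma_0\subset Y_0$ be the strict transform of the cone over $\Sigma$. Fix a line $\Lambda\subset\mathbb P^n$ disjoint from this cone. We also write $\Lambda$ for its strict transforms.

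### 4.1. An irreducible curve with the same germ as $\Gamma_0$

**Lemma 4.1.** *There are a smooth irreducible curve $\Gamma\subset Y_0$ and an integer $m$ with the following properties.*

1. *Near $E$, the curve $\Gamma$ is the image of $\Gamma_0$ under a local biholomorphism of $(\mathbb C^n,0)$ tangent to the identity.*
2. *Every form of degree $i\le d+3$ vanishing on $\Sigma$ is the restriction to $E$ of a section of $mH-iE$ vanishing on $\Gamma$.*
3. *The scheme $\Gamma\cap\Lambda$ has length at least $m$.*

*Proof.* By (F2), there is a smooth complete intersection surface $T\subset Y_0$ containing $\Gamma_0\sqcup\Lambda$, with $K_T$ ample. Adjunction gives $\Lambda^2<0$ on $T$. The divisor $\Theta=(3H-E)|_T-\Lambda$ is ample, since $2H-E$ is ample and $H|_T-\Lambda$ is free.

Let $s_0$ and $s_\Lambda$ be the equations of $\Gamma_0$ and $\Lambda$ on $T$. Choose a cubic form $Q$ that vanishes on $\Lambda$ and has $Q(p)=1$. For large $j$ and general $w\in H^0(T,\Gamma_0+j\Theta)$, let $\Gamma\subset T$ be the zero scheme of
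$$s=s_0\,(Q/s_\Lambda)^j+e^jw .$$
By Bertini's theorem, $\Gamma$ is smooth and irreducible away from $E$. It agrees with $\Gamma_0$ modulo $e^j$, so it is smooth and irreducible everywhere.

(1) Represent the points $a\in\Sigma$ by vectors with first coordinate $1$. The branches of $\Gamma$ have the form $t\mapsto ta+t^{j+1}w_a(t)$ in $\mathbb C^n$. Choose forms $Q_a$ of degree $j+1$ with $Q_a(a')=\delta_{aa'}$. Then $x\mapsto x+\sum_aQ_a(x)\,w_a(x_1)$ is the required biholomorphism.

(2) Regard the form $f$ as a section of $i(H-E)$. It vanishes on $\Gamma_0$, so $f|_T=s_0f'$. For large $j$, Serre vanishing extends $f'ws_\Lambda^j$ to a section $\tilde f$ of $i(H-E)+j(3H-E)$ on $Y_0$. The section $fQ^j+e^j\tilde f$ of $(i+3j)H-iE$ restricts to $f$ on $E$ and to $f's_\Lambda^js$ on $T$. Put $m=3j+d+3$, and multiply by a power of a linear form equal to $1$ at $p$.

(3) The length is $\Gamma\cdot\Lambda=j(3-\Lambda^2)\ge4j$, which is at least $m$ for large $j$. ∎

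### 4.2. Two curves over $p$

Let $Y=\mathrm{Bl}_\Gamma Y_0$, with exceptional divisor $F$. The fibre of $Y$ over $p$ is $\hat E=\mathrm{Bl}_\Sigma E$. Put
$$B_i=mH-iE-F .$$

The forms $f_i$ define a morphism $\varphi=[f_2:\dots:f_n]\colon\hat E\to\mathbb P^{n-2}$. Let $Z$ be a general fibre. It is the strict transform of the smooth complete intersection curve $\{f_i=\lambda_if_2,\ i\ge3\}$, which contains $\Sigma_0$ and misses $o$. Its normal bundle in $\hat E$ is trivial. Therefore
$$2g(Z)-2=d^{n-2}\big((n-2)d-n\big),\qquad\deg N_{Z/Y}=-d^{n-2},$$
$$H\cdot Z=B_d\cdot Z=0,\qquad B_{d+1}\cdot Z=d^{n-2}. \tag{4.1}$$

Let $\ell\subset\hat E$ be the strict transform of the line $\{x_3=\dots=x_n=0\}$, which contains $d+1$ points of $\Sigma$. It lies in a special fibre of $\varphi$, so it misses $Z$. We have $B_d\cdot\ell=-1$ and $B_{d+1}\cdot\ell=0$.

Lemma 4.1(2) has three consequences.

- **(a)** The form $f_3$ gives a divisor $\Delta\in|B_d|$ disjoint from $Z$. It contains $\ell$, since $B_d\cdot\ell<0$.
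- **(b)** The bundles $B_{d+1}$, $B_{d+2}$ and $B_{d+3}$ have no base points on $\hat E$. Indeed, for each $k\ge1$, the products of the $f_i$ with forms of degree $k$ vanishing at $o$ generate the ideal sheaf of $\Sigma$.
- **(c)** Global sections generate $I_Z\otimes B_{d+2}$ along $Z$. Use $e\cdot H^0(B_{d+3})$ together with the lifts of the products of $f_i-\lambda_if_2$ with quadrics vanishing at $o$.

We now check that $\ell$ satisfies the hypotheses of §3.

For (H1), use local coordinates in which $\Gamma=\Gamma_0$. Then $\ell$ is the transverse intersection of $\hat E$ and the strict transforms of the hyperplanes $\{x_i=0\}$, $i\ge3$. Near $\ell$, these strict transforms have class $-E-F$. The weights are therefore $(1,d,\dots,d)$.

For (H2), take $N=B_{d+1}+kH$ with $k$ large. The bundle $B_{d+1}$ is relatively very ample over $\mathbb P^n\setminus\{p\}$. Together with (b), this shows that $N$ is free and contracts only curves in $\hat E$.

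By the description of the sections in (b), a contracted curve is contracted both by $\varphi$ and by the projection from $o$. The exceptional divisors over $\Sigma_0$ map isomorphically under $\varphi$. So the curve is the strict transform of a line through $o$ contained in $\{f_3=\dots=f_n=0\}$. The only such curve is $\ell$, and (H2) follows.

### 4.3. The manifold $X$

In the notation of §3, let $g_1$ be the ray of $\hat E$, and put
$$v_i=g_1+i(g_2+\dots+g_{n-1})\qquad(0\le i\le d).$$
Thus $v_d=u_1+u_2$. Obtain $\tilde U$ from $U^-$ by star subdivisions at $v_1,\dots,v_{d-1}$, in this order. Its maximal cones are
$$\langle u_a,v_{i-1},v_i,\hat g\rangle\ \ (a=1,2;\ 1\le i<d),\qquad\langle u_1,u_2,v_{d-1},\hat g\rangle,\qquad\langle u_1,u_2,g_2,\dots,g_{n-1}\rangle ,$$
where $\hat g$ stands for all but one of $g_2,\dots,g_{n-1}$. These cones are smooth.

Let $X$ be the corresponding resolved antiflip of $\ell$. It is projective by Lemma 3.1. Since $\ell$ lies over $p$, there is a birational morphism $\sigma\colon X\to\mathbb P^n$. It is an isomorphism outside the image $\bar\Gamma$ of $\Gamma$.

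One more subdivision, at $v_d$, gives a blow-up $Y'\to X$ along a copy of $\mathbb P^{n-2}$. The same fan arises from $U$ by subdividing at $v_1,\dots,v_d$. So $Y'$ is also obtained from $Y$ by $d$ blow-ups along smooth curves. The first centre is $\ell$. Each later centre is the intersection of the last exceptional divisor with the strict transform of the local surface $\Pi=\{x_3=\dots=x_n=0\}$.

Let $E_1,\dots,E_d$ be the total transforms on $Y'$ of these exceptional divisors. Then, as divisors on $Y'$,
$$\Delta\ge E_1\ge\dots\ge E_d. \tag{4.2}$$

The pull-back to $Y'$ of any class $L$ on $X$ is uniquely of the form
$$L=\nu H+\alpha B_d+\beta B_{d+1}-\sum_{i=1}^dt_iE_i,\qquad\alpha=\sum_{i=1}^d t_i. \tag{4.3}$$
The relation holds because $Y'\to X$ contracts the curve in which $E_d$ meets the strict transform of $\Pi$. On that curve, $B_d$ and all the $E_i$ have degree $-1$, while $H$ and $B_{d+1}$ have degree $0$.

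**Lemma 4.2.**

1. *There is a finite set $\mathcal C$ of curves in $\sigma^{-1}(p)$ such that every class nonnegative on $\mathcal C$ satisfies $\beta\ge t_1\ge\dots\ge t_d\ge0$.*
2. *Suppose $\beta>0$, $\ \alpha+\beta/2\ge\sum\max(t_i,0)$ and $L\cdot\Lambda\ge0$. Then $L$ is $(\beta/2)$-positive along $Z$.*

*Proof.* (1) Take the images in $X$ of the following curves of $Y'$.

- A line in a fibre of the last blow-up. Its degree is $t_d$.
- For $i<d$, the strict transform of a line in a fibre of the $i$-th blow-up that meets the next centre. Its degree is $t_i-t_{i+1}$.
- The strict transform of the line $\{x_3=x_1,\ x_4=\dots=x_n=0\}\subset E$. This line contains $d$ points of $\Sigma$ and meets $\ell$ at $[0:1:0:\dots:0]$. Its degree is $\beta-t_1$.

(2) We have $\alpha+\beta>0$. By Lemma 4.1(3), $B_d\cdot\Lambda=B_{d+1}\cdot\Lambda\le0$. Hence $\nu\ge0$. Since $2B_{d+1}=B_d+B_{d+2}$,
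$$L\equiv\frac\beta2B_{d+2}+\nu H+\Big[\Big(\alpha+\frac\beta2\Big)\Delta-\sum t_iE_i\Big].$$
The divisor in brackets is effective by (4.2), and it misses $Z$. Push this identity forward to $X$, which changes nothing near $Z$, and use (c). ∎

By (4.1), when $L\cdot Z=\beta d^{n-2}$, inequality (2.3) reads
$$n(n-1)\beta\ge c\big((n-2)d-2n+2\big).$$
For $d=10n$ and $n\ge3$, the factor multiplying $c$ exceeds $4n(n-1)$. So Corollary 2.2 forces
$$c<\beta/4. \tag{4.4}$$

Let $L$ be any Kähler class on $X$. Then $\beta>0$ because $L\cdot Z>0$. By Lemma 4.2(1) and (4.3), the other hypotheses of Lemma 4.2(2) hold too. So $L$ is $(\beta/2)$-positive along $Z$. By (4.4), $L$ contains no metric with $S\ge0$. This proves Theorem A(1). ∎

**Remark.** The manifold $Y'$ is an iterated blow-up of $\mathbb P^n$ along smooth centres, so it has a Kähler metric with $S>0$ by [MY, SW1]. The single blow-down $Y'\to X$ destroys this property.

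## 5. Proof of Theorem A(2)

Let $n\ge4$, and keep $\sigma\colon X\to\mathbb P^n$ from §4. Fix a very ample divisor $A_0=q_0H-D$ on $X$, with $D$ exceptional and $I_\Lambda\otimes A_0$ globally generated. By the negativity lemma, $D$ is effective and its support is the whole exceptional locus. Since $\sigma(D)$ is a curve,
$$D\cdot H^2\equiv0,\qquad D\cdot H\cdot A_0^{n-2}>0. \tag{5.1}$$

We will choose a large integer $r>2n$, and then a large integer $q\ge1$. Put $A=A_0+qH$.

### 5.1. Construction of $V$

Let $\mathsf M$ be an $r\times(r+1)$ matrix of sections of $A$, general subject to its first column vanishing on $\Lambda$. Put
$$\tilde X=\{(x,v)\in X\times\mathbb P^r:\ \mathsf M(x)v=0\}.$$
Let $\pi\colon\tilde X\to X$ be the projection, and let $h$ be the hyperplane class of $\mathbb P^r$.

The $r$ equations are general sections of $A+h$ vanishing on the curve $\Lambda\times\{v_0\}$, where $v_0=[1:0:\dots:0]$. By (F2) and the Lefschetz theorem, $\tilde X$ is a smooth connected $n$-fold with
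$$H^2(\tilde X,\mathbb R)=H^2(X,\mathbb R)\oplus\mathbb Rh .$$

Let $W\subset X$ be the scheme defined by the maximal minors of $\mathsf M$. By Bertini's theorem for degeneracy loci, $W\setminus\Lambda$ is reduced of codimension two and meets $D$ properly. For the same reason, $W$ misses $Z$ and the curves of $\mathcal C$, all of which are disjoint from $\Lambda$.

The map $\pi$ is an isomorphism over $X\setminus W$ and has positive-dimensional fibres over $W$. Its exceptional locus is a divisor because $X$ is smooth. That divisor is irreducible because the Picard number increases by one. Hence $W$ is irreducible.

On $\tilde X$, the vector of signed maximal minors equals $v$ times a section of $rA-h$. The divisor $G$ of this section is supported over $W$, so it has no component in common with $\pi^*D$. Adjunction and the equality $[\tilde X]=(A+h)^r$ give
$$G\sim rA-h,\qquad K_{\tilde X}=K_X+G,\qquad\pi_*(h^i)=\binom riA^i,\qquad\pi_*(G\cdot h)=\binom{r+1}2A^2. \tag{5.2}$$

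Now regard the entries of $\mathsf M$ as forms of degree $q_0+q$ on $\mathbb P^n$. Let $V\subset\mathbb P^n$ be the scheme defined by their maximal minors. Its support $\sigma(W)\cup\bar\Gamma$ has codimension two. By the Hilbert–Burch theorem, $V$ is Cohen–Macaulay of pure codimension two. Since $\bar\Gamma$ has codimension $n-1\ge3$, the scheme $V$ is irreducible and generically reduced. Being Cohen–Macaulay, it is reduced.

**Lemma 5.1.** $\mathrm{Bl}_V\mathbb P^n\cong\tilde X$.

*Proof.* The blow-up is the closure of the graph of the map given by the minors. This closure is the image of $\tilde X$ in $\mathbb P^n\times\mathbb P^r$. So it suffices to show that $\sigma$ embeds every scheme-theoretic fibre of $\tilde X\to\mathbb P^r$.

For $v\ne v_0$, the vanishing of $\mathsf Mv$ on a length-two subscheme of $X$ imposes $2r$ independent conditions on $\mathsf M$. The pairs consisting of such a subscheme and a point $v$ form a family of dimension $2n+r<2r$. Hence these fibres have length at most one.

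The fibre over $v_0$ is cut out by $r>n$ general sections of $I_\Lambda\otimes A$. It therefore equals $\Lambda$, which $\sigma$ embeds. ∎

### 5.2. Nonexistence of metrics

Suppose a Kähler class $\tilde L$ on $\tilde X$ contains a metric with $S\ge0$. Rescale it to have degree $1/r$ on a line in a fibre of $\pi$. Then
$$\tilde L=L-G/r=L'+h/r,\qquad L'=L-A,$$
for classes $L,L'$ on $X$. Write their coordinates (4.3) without and with primes respectively.

Since $W$ misses $Z$ and $\mathcal C$, and $\tilde X$ contains $\Lambda\times\{v_0\}$, we have
$$\tilde L\cdot Z=\beta d^{n-2},\qquad\beta\ge t_1\ge\dots\ge t_d\ge0,\qquad L'\cdot\Lambda>0. \tag{5.3}$$
In Steps 1 and 2, all constants are independent of $r$, $q$ and $\tilde L$.

**Step 1: $\beta$ is bounded.** The coordinates $\alpha',\beta',t_i'$ differ from $\alpha,\beta,t_i$ by the corresponding coordinates of $A_0$, which are fixed. If $\beta$ is large, then $\beta'\ge\beta/2$ and $\alpha'+\beta'/2\ge\sum\max(t_i',0)$. By Lemma 4.2(2), $L'$ is then $(\beta'/2)$-positive along $Z$. So is $\tilde L$, because $h$ is free and $\pi$ is an isomorphism near $Z$. This contradicts (4.4).

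It now follows from (5.3) that
$$L'=\nu'H+P,$$
where $P$ lies in a fixed bounded set and $\nu'\ge-C$.

**Step 2: for large $r$, $\nu'$ is bounded above.** Fix $c>0$ such that $P+(u-1)A_0$ is ample for all such $P$ and all $u\ge c/2$. Suppose $\nu'\ge2cq_0$. The class
$$\tilde L_u=\tilde L-uD=(\nu'-uq_0)H+(P+uA_0)+h/r$$
is ample for $u=c$, and hence for $0\le u\le c$. So Proposition 2.1 applies to the divisor $\pi^*D$, with $\rho$ the squared norm of its equation in a suitable metric. It gives
$$\int_0^cG\cdot(\tilde L^{n-1}-\tilde L_u^{n-1})\,du\ \le\ \int_0^c\big[(K_X+D)\cdot\tilde L_u^{n-1}-K_X\cdot\tilde L^{n-1}\big]\,du. \tag{5.4}$$

After expansion, every term on the right contains a factor $D$. Push these terms forward to $X$, using (5.2) and $\binom rir^{-i}\le1$. Since $D\cdot H^2\equiv0$, the right side is at most $C(\nu'+q)$.

By (F1), the integrand on the left is nonnegative. For $u\ge c/2$ it is at least
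$$u\,G\cdot D\cdot\tilde L_u^{n-2}\ \ge\ u\,G\cdot D\cdot\frac hr\cdot\Big(\frac{\nu'}2H+A_0\Big)^{n-3}=u\,\frac{r+1}2\,D\cdot A^2\cdot\Big(\frac{\nu'}2H+A_0\Big)^{n-3}.$$
By (5.1) and $n\ge4$, the left side of (5.4) is therefore at least $C^{-1}r(\nu'+q)$. This is impossible once $r$ exceeds a constant.

Fix such an $r$. Then $\nu'<2cq_0$, so $L'$ lies in a bounded set independent of $q$.

**Step 3: the contradiction.** By (5.2), uniformly for $L'$ in this bounded set,
$$K_{\tilde X}\cdot\tilde L^{n-1}=(K_X+rA-h)\cdot\Big(L'+\frac hr\Big)^{n-1}=r^{1-n}\left[r\binom r{n-1}-\binom rn\right]q^n+O(q^{n-1}).$$
The coefficient of $q^n$ is positive. So for large $q$ the total scalar curvature of $\tilde L$ is negative, contradicting $S\ge0$. This proves Theorem A(2). ∎

## 6. Proof of Theorem B

Let $M$ be rationally connected of dimension $n\ge3$. We use the following standard facts [K2, II.3, II.7 and IV.3].

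- Classes of rational curves span $N_1(M)_{\mathbb R}$.
- By smoothing combs, the class of any rational curve is a difference of classes of very free curves. A sum of classes of very free curves is again such a class.
- A general deformation of a very free curve is embedded and misses any given subvariety of codimension at least two.

**Choice of curves.** After blowing up a point, we may assume that some divisor has odd degree on some rational curve. Choose very free classes $z_1,\dots,z_k$ spanning $N_1(M)_{\mathbb R}$, such that some divisor has odd degree on $z_1$. Put $z_0=z_1+2\sum_{i=1}^k z_i$.

Choose disjoint smooth rational curves $C_0,C_1,\dots,C_k$, with $C_0$ of class $z_0$ and $C_i$ of class $z_0+z_i$. Then:

$(\dagger)$ The classes of $C_1,\dots,C_k$ span $N_1(M)_{\mathbb R}$, and $C_0$ is a combination of them with strictly positive coefficients.

Fix a very ample divisor $H$ and put $P=H/(H\cdot C_0)$. Then $P\cdot C_i>1$ for $i\ge1$. Let $J$ be a divisor whose degree $\mu=J\cdot C_0$ is positive and minimal. Then $\mu$ divides the degree of every divisor on $C_0$, so $\mu$ is odd.

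**Construction of $X$.** For a large integer $t$, put
$$A_1=\dots=A_{n-2}=tH,\qquad A_{n-1}=tH+J,\qquad A=\sum A_j .$$
Take general members of the systems $|A_j|$ containing $R=\bigsqcup C_i$.

On $\mathrm{Bl}_RM$, their strict transforms are very ample. They cut out a smooth irreducible curve transverse to the exceptional divisor. This curve meets each fibre over $R$ in a linear subspace, hence in at most one point. So in $M$ the hypersurfaces cut out a nodal curve $R\cup\Gamma$, with $\Gamma$ smooth and irreducible. The number of nodes on $C_i$ is
$$s_i=A\cdot C_i-\deg N_{C_i/M}=(A+K_M)\cdot C_i+2 .$$

Let $Y=\mathrm{Bl}_\Gamma M$, with exceptional divisor $F$. The strict transforms $G_j\sim A_j-F$ of the hypersurfaces intersect transversally, exactly along the strict transform of $R$. At a node, this follows from the local ideals $(y_1,\dots,y_{n-2},xy)$ of $R\cup\Gamma$ and $(y_1,\dots,y_{n-2},y)$ of $\Gamma$.

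For large $t$, all the degrees $G_j\cdot C_i$ are negative. The weights of $C_0$ are
$$w_j=s_0-A_j\cdot C_0=(n-2)\,t\,H\cdot C_0+O(1).$$
They satisfy $w_1-w_{n-1}=\mu$ and $w_j\equiv2\pmod\mu$. Since $\mu$ is odd, (H1) holds for $C_0$.

Put $N=A+K_M+2P-F$. Then $N\cdot C_0=0$, and $N\cdot C_i>0$ for $i\ge1$. For each $j$, the class $N-G_j$ is the pull-back of an ample class on $M$. As $G_j$ is relatively ample, $N-(1-\epsilon)G_j$ is ample for small $\epsilon>0$. It follows that $N$ is nef, and big on every subvariety not contained in $\bigcap G_j$. So (H2) holds.

Let $X$ be a resolved antiflip of $C_0$.

**The ample cone of $X$.** Let $L$ be an ample class on $X$. Rescale it so that its strict transform on $Y$ is $L_Y=L_0-F$, with $L_0$ a class on $M$. Write $L\equiv N'+\sum m_jG_j'+\Xi$ as in Lemma 3.1.

The class $Q=L_0-A-K_M$ satisfies
$$Q\cdot C_i>2\quad(i\ge1),\qquad Q\cdot C_0=2-\sum m_jw_j\le2 .$$
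By $(\dagger)$, $Q$ lies in a bounded set independent of $t$ and $L$, and $Q\cdot C_0>0$. Therefore $|m|:=\sum m_j=O(1/t)$. On $Y$ we get
$$N'=L_Y-\sum m_jG_j=(1-|m|)(A+Q'-F),$$
where $Q'$ is a bounded class on $M$.

The class $N'$ is nonnegative on every $C_i$. For each $j$, it is also the sum of $(1-|m|)G_j$ and the pull-back of an ample class. Hence $N'$ is nef.

**The total scalar curvature.** Work on a common resolution $X'$ of $X$ and $Y$, and let $F'$ be the strict transform of $F$. The normal bundle $N_{\Gamma/M}$ maps generically isomorphically to $\bigoplus A_j|_\Gamma$, so $\deg N_{\Gamma/M}\le A\cdot\Gamma$. By (F1),
$$F'\cdot L^{n-1}\ge F\cdot N'^{\,n-1}=(1-|m|)^{n-1}\big[(n-1)(A+Q')\cdot\Gamma-\deg N_{\Gamma/M}\big].$$
Since $A\cdot\Gamma=(n-1)H^nt^n+O(t^{n-1})$, this gives
$$F'\cdot L^{n-1}\ge(n-1)(n-2)H^n\,t^n-O(t^{n-1}).$$

The class $L_0=A+O(1)$ is ample on $M$, and $L_0-L$ is effective on $X'$ by the negativity lemma. Hence $H\cdot L^{n-1}\le H\cdot L_0^{n-1}=O(t^{n-1})$. As $K_M+CH$ is ample for a fixed $C$, we get $K_M\cdot L^{n-1}\ge-O(t^{n-1})$.

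Finally, $K_{X'}-K_M-(n-2)F'$ is effective. Therefore
$$K_X\cdot L^{n-1}=K_{X'}\cdot L^{n-1}\ge(n-1)(n-2)^2H^n\,t^n-O(t^{n-1}).$$
The error term is uniform in $L$. So for large $t$ we have $K_X\cdot L^{n-1}>0$ for every Kähler class $L$. ∎
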